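# Self-avoiding walk is mean-field on groups with large nilpotent quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $D_0$ such that self-avoiding walk satisfies the bubble condition on every Cayley graph of polynomial growth of degree at least $D_0$. On each such graph, the number of self-avoiding walks of length $n$ lies between two constant multiples of $\mu^n$. The generating set is arbitrary and no small parameter enters the proof. More generally, our results hold whenever a group acting freely and quasi-transitively on the graph has a torsion-free nilpotent quotient of sufficiently large Hirsch length. If there are arbitrarily large such quotients, the probability that the walk ends at a given vertex decays faster than any power of its length.

## 1 Introduction

A walk in a graph is called *self-avoiding* if its vertices are pairwise distinct. Such walks are the basic model of a linear polymer. Two questions have guided their study: how many of them have length $n$, and where does a uniformly chosen one end? On every quasi-transitive graph of dimension greater than four the model is expected to be *mean-field*, whatever the local structure of the graph. In particular, the number of walks should grow purely exponentially. We refer to [18] for background.

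For $\mathbb Z^d$ with $d\ge5$ this was proved by Hara and Slade [12], using the lace expansion of Brydges and Spencer [3]. Arguments which avoid the expansion were found recently by Duminil-Copin and Panis [6] and by Duminil-Copin, Markar, Panis and Slade [5]. All of these proofs are perturbative. They need a weak interaction, spread-out steps, or numerical estimates specific to one lattice.

Outside Euclidean space, mean-field estimates have come from non-amenability. They were obtained for hyperbolic tilings by Madras and Wu [19], for graphs of large girth by Nachmias and Peres [20], and for non-unimodular transitive graphs by Hutchcroft [13]. Lehner, Lindorfer and Panagiotis [15] treated all transitive graphs with infinitely many ends, by cutting walks at finite separators. One-ended amenable graphs offer neither expansion nor finite separators. For those which carry a height function, the available tools are the bridge theorems of Grimmett and Li [8] and Lindorfer [16], which control the number of walks up to a factor $e^{O(\sqrt n)}$; see also Grimmett [7].

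This paper gives a non-perturbative argument which applies to non-commutative groups of polynomial growth. Let $G$ be a connected, locally finite graph. We say that $G$ has *nilpotent rank at least $H$* if some group of automorphisms, acting freely on the vertices with finitely many orbits, maps onto a torsion-free nilpotent group of Hirsch length at least $H$.

Write $c_n$ for the number of self-avoiding walks of length $n$ from a vertex $o$. The *connective constant* $\mu=\lim c_n^{1/n}$ exists and does not depend on $o$ [10]. The critical two-point function is $\mathcal G(u,v)=\sum_w\mu^{-|w|}$, where $w$ runs over the self-avoiding walks from $u$ to $v$.

**Theorem 1.1.** *There is an absolute constant $H_0$ with the following property. If $G$ has nilpotent rank at least $H_0$, then for every vertex $o$ the bubble condition*
$$\sum_{v}\mathcal G(o,v)^2<\infty$$
*holds, and there are $C_1,C_2>0$ such that $C_1\mu^n\le c_n\le C_2\mu^n$ for every $n\ge0$.*

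Our second result concerns the endpoint. Let $\mathbb P_n$ be the uniform measure on self-avoiding walks $(w_0,\dots,w_n)$ starting at $o$.

**Theorem 1.2.** *For every $p>0$ there is $H(p)$ with the following property. If $G$ has nilpotent rank at least $H(p)$, then there is $C>0$ such that $\mathbb P_n(w_n=v)\le Cn^{-p}$ for every vertex $v$ and every $n\ge1$.*

By Gromov's theorem [9], a group of polynomial growth has a torsion-free nilpotent subgroup of finite index. By Bass's formula [1], the degree of growth is at most the square of the Hirsch length of this subgroup. Taking $D_0=H_0^2$ gives the following result.

**Theorem 1.3.** *There is an absolute constant $D_0$ such that the conclusions of Theorem 1.1 hold on every Cayley graph of polynomial growth of degree at least $D_0$.*

This covers periodic graphs in high dimension through Theorem 1.1, but no large Euclidean quotient is needed. For example, Theorem 1.3 applies to the free nilpotent groups on two generators of large class, whose abelianisation is $\mathbb Z^2$. Theorem 1.1 also applies to many groups of exponential growth, such as $\mathbb Z\wr\mathbb Z$ and all groups with a finite-index subgroup mapping onto a non-abelian free group. For these, Theorem 1.2 holds with every $p$.

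Our constant $D_0$ is very large, whereas the conjectured threshold is $5$. We do not obtain a scaling limit, and we say nothing about groups without large nilpotent quotients.

### 1.1 Tools and proof methods

We project the walk to the nilpotent quotient and fix a large abelian normal subgroup $N$ of it. The proof combines two operations.

The first is *resampling at gates*. A gate is a short piece of the walk which separates the past from the future so robustly that the future may be translated by elements of $N$. Many gates can be resampled independently. A walk with many gates is therefore unlikely to satisfy a prescribed relation.

The second is *switching*. We slide one walk along $N$ until it has just left another, join the two by a short connector, and exchange their arms. This gives two self-avoiding walks, each with a marked gate. There are polynomially many placements, while the operation can only be undone at gates. So either the new walks have many gates, or we gain a polynomial factor. Iterating a bounded number of times shows that walks with a prescribed displacement are rare. One last switching, along the centre, then bounds the number of all walks.

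Each of these inequalities has the same number of walks on both sides. Hence the unknown correction to $\mu^n$ cancels, which is why no small parameter is required.

Non-commutativity causes two difficulties. Displacements do not add up under switching, so we follow the pieces of the original walks through the iteration. Moreover, the translation produced at a gate depends on the position of the gate, and may be strongly sheared. We deal with this by comparing the ranges of the walk in three different quotients.

Several ingredients have precedents. Counting the placements at which two objects touch goes back to the polygon joining of Madras [17]. Resampling local patterns is due to Kesten [14], and was used to delocalise the endpoint in [4]. Cut times of a projection were used by Bolthausen, Sznitman and Zeitouni [2] for random walks in random environment. Gates play a role similar to that of the separators in [15].

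### 1.2 Paper organisation

Section 2 sets up the projection and our notation. Gates are studied in Section 3 and switching in Section 4. In Section 5 we combine them to estimate walks with a prescribed displacement. Section 6 treats walks whose projection is bounded, and Section 7 completes the proofs of Theorems 1.1 and 1.2.

## 2 Definitions and basic background

We abbreviate self-avoiding walk to SAW. A walk $w$ has length $|w|$, initial vertex $w^-$ and terminal vertex $w^+$.

### 2.1 Nilpotent groups

We use the following standard facts [21]. Finitely generated nilpotent groups are residually finite, and their subgroups are finitely generated. A maximal abelian normal subgroup of a nilpotent group is its own centraliser. The upper central series of a torsion-free nilpotent group has torsion-free factors.

**Lemma 2.1.** *Let $L$ be a finitely generated torsion-free nilpotent group of Hirsch length at least $r^2$. Then $L$ has a normal subgroup $N\cong\mathbb Z^r$, with a basis $e_1,\dots,e_r$ in which conjugation acts by upper unitriangular matrices.*

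*Proof.* Let $N'$ be a maximal abelian normal subgroup, of rank $m$. Intersecting $N'$ with the upper central series and refining, we find a basis in which $L$ acts by upper unitriangular matrices. The action of $L/N'$ is faithful, so the Hirsch length of $L$ is at most $m+\binom m2\le m^2$. Hence $m\ge r$, and the first $r$ basis vectors span a suitable $N$. ∎

We write $N_a=\langle e_1,\dots,e_a\rangle$, with $N_0$ trivial. These subgroups are normal in $L$, and $Z:=N_1$ is central.

### 2.2 Cells and projections

Fix a group $\Gamma$ acting freely on $G$ with finitely many orbits, and a surjection $\phi\colon\Gamma\to L$, where $L$ is as in Lemma 2.1. We shall sometimes replace $\Gamma$ by a subgroup of finite index. The definitions below apply to such subgroups too.

A *transversal* is a connected set $Q$ of vertices meeting each orbit exactly once. Every non-empty connected set meeting each orbit at most once extends to a transversal. Indeed, if some orbit is missed, then an edge joins an orbit which is met to one which is not, and a translate of this edge starts in the set.

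Fix a transversal $Q$. The sets $\gamma Q$ are the *cells*, and the *projection* is defined by $\pi(v)=\phi(\gamma)$ for $v\in\gamma Q$. The finite symmetric set
$$S=\{\pi(u)^{-1}\pi(v): u\text{ and }v\text{ are adjacent}\}$$
generates $\phi(\Gamma)$. Let $d$ be the associated left-invariant word metric. Every path in this metric lifts to a sequence of adjacent cells, starting from any cell above its first point.

For a walk $w$, let $\pi(w)$ be the set of projections of its vertices. Let $\rho_a(w)$ be the number of cosets of $N_a$ met by $\pi(w)$. We call $\rho(w):=\rho_0(w)$ the *range* of $w$, and
$$D(w)=\pi(w^-)^{-1}\pi(w^+)$$
its *displacement*. Both are invariant under translations by $\Gamma$.

**Lemma 2.2.** *Let $Y=N_b$. There are a finite-index subgroup $\Gamma'\supseteq\phi^{-1}(Y)$ and a transversal $Q'$ for $\Gamma'$ whose associated set $S'$ has the property that $S'\cap Y$ generates $Y$.*

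*Proof.* Put $\Gamma_Y=\phi^{-1}(Y)$, and choose $\gamma_1,\dots,\gamma_b\in\Gamma_Y$ whose images generate $Y$. Let $W$ be a finite connected set containing a vertex $v$ and all the $\gamma_av$. Only finitely many $\gamma\in\Gamma$ satisfy $\gamma W\cap W\neq\emptyset$. As $L/Y$ is residually finite, some finite-index subgroup $\Gamma'\supseteq\Gamma_Y$ contains none of them except those in $\Gamma_Y$. Thus two vertices of $\Gamma_YW$ in the same $\Gamma'$-orbit are in the same $\Gamma_Y$-orbit.

By the extension argument above, the $\Gamma_Y$-orbits in $\Gamma_YW$ have a connected set of representatives containing $v$. Extend it to a transversal $Q'$ for $\Gamma'$. The new projection maps the connected set $W$ into $Y$, sends $v$ to the identity, and sends $\gamma_av$ to $\phi(\gamma_a)$. So each $\phi(\gamma_a)$ is a product of elements of $S'\cap Y$. ∎

**Remark 2.3.** The old and new projections differ by right multiplication by elements of a fixed finite set. Hence each $\rho_a$ changes by at most a bounded factor. If the old displacement of a walk lies in a given coset of $Z$, then the new one lies in one of boundedly many cosets of $Z$.

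### 2.3 Weights

We count SAWs up to translation by $\Gamma$, or equivalently we let them start in $Q$. Put $z_c=1/\mu\le1$ and fix $z\in[z_c/2,z_c)$. The *weight* of a walk is $z^{|w|}$, the weight of a tuple is the product of the weights of its entries, and the weight of a set is the sum over its elements. Passing to a subgroup of finite index multiplies the weight of a set of walks by the index.

Let $\chi=\chi(z)<\infty$ be the weight of all SAWs, and let $\chi_K=\chi_K(z)$ be the weight of those of range at most $K$. Constants $c,C>0$ may change from line to line. They may depend on the graph and the other fixed data, but never on $z$ or $K$.

## 3 Gates

In this section and the next we fix $0\le b<r$, put $Y=N_b$, and assume that $S\cap Y$ generates $Y$. We identify $Y$ with $\mathbb Z^b$.

Choose $\ell_0\ge|Q|$ with the following property. For every vertex $u$, every $\xi\in\{0,1\}^b\subseteq Y$ and every orbit, there is a SAW from $u$ of length at most $\ell_0$ which has displacement $\xi$, projects into $\pi(u)Y$, and ends in that orbit. Such walks exist: write $\xi$ as a word in $S\cap Y$, follow the corresponding cells, and erase loops.

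For a walk $w$, let $\|\cdot\|_w$ be the word norm on $Y$ with respect to the generators
$$xsx^{-1},\qquad x\in\pi(w),\ s\in S\cap Y .$$
Since $Y$ is abelian, this norm depends only on the cosets of $Y$ met by $\pi(w)$. The *gap* between $A,A'\subseteq L$ is the least value of $\|y\|_w$ over all $y\in Y$ with $yA\cap A'\ne\emptyset$. It is infinite if there is no such $y$.

A *sojourn* of $w$ is a maximal sub-walk projecting into a single coset of $Y$. A *gate* is a sojourn $\kappa$ of length at most $\ell_0$. If $w_<$ and $w_>$ are the parts of $w$ strictly before and after $\kappa$, then the *strength* of $\kappa$ is the smallest of the three gaps between $\pi(w_<)$, $\pi(\kappa)$ and $\pi(w_>)$.

Gates of positive strength have pairwise disjoint projections. So $w$ has at most $\rho(w)$ of them.

**Construction 3.1.** Let $\kappa$ be a gate of $w$. Choose a SAW $\kappa'$ of length at most $\ell_0$ which starts at $\kappa^-$, projects into $\pi(\kappa^-)Y$, and ends at $\gamma\kappa^+$ for some $\gamma\in\Gamma$. Replace $\kappa$ by $\kappa'$, and $w_>$ by $\gamma w_>$. We call this *refilling* the gate.

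Here $\phi(\gamma)\in Y$. Refilling therefore preserves the sequence of cosets of $Y$ visited, and with it the list of gates and the norm $\|\cdot\|_w$.

**Lemma 3.2.** *Put $\lambda=4\ell_0k$, and refill $k$ gates of a SAW, each of strength greater than $\lambda$. The result is a SAW. The strength of every gate changes by at most $\lambda$, and the range increases by at most $(\ell_0+1)k$.*

*Proof.* A step inside a coset of $Y$ multiplies the projection on the left by an element of norm at most $1$. So in Construction 3.1 we have $\|\phi(\gamma)\|_w\le2\ell_0$, and every point of $\pi(\kappa')$ differs from $\pi(\kappa^-)$ by an element of norm at most $\ell_0$.

After $k$ refillings, the projection of each new vertex thus differs by an element of norm at most $2\ell_0k$ from that of an old vertex in the same sojourn. The same holds with old and new interchanged. Hence strengths change by at most $\lambda$.

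The refilled gates still have positive strength. So the new fillings and the $k+1$ pieces outside them have pairwise disjoint projections, and each of them is self-avoiding. Finally, the outside pieces had disjoint projections in the old walk, so their ranges sum to at most the old range. ∎

**Proposition 3.3.** *Let $b\ge2$, $0<\theta\le1/4$ and $C_0\ge1$. Let $K\ge1$, $k=\lceil K^\theta\rceil$, and let $\Delta\subseteq L$ be finite. Consider the SAWs $w$ with $\rho(w)\le C_0K$ which have a sub-walk*

- *whose displacement lies in $\Delta Z$, and*
- *which contains at least $k$ gates of $w$ of strength greater than $k^3$.*

*Their weight is at most $C|\Delta|\,K^{5-\theta(b-1)/2}\,\chi_{CK}$.*

*Proof.* We may assume that $K$ is large. Let $w$ be such a walk, and fix a sub-walk as in the statement.

We first choose $k$ gates which can be recognised after refilling. Put $t_n=k^3-3n\lambda$, and let $m_n$ be the number of gates in the sub-walk with strength greater than $t_n$. As long as $t_n\ge0$, we have $k\le m_n\le C_0K$. Hence there is $n\le Ck\log K$ with
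$$m_{n+1}<\Big(1+\frac1{2k}\Big)m_n .$$
For large $K$ we also have $t_{n+1}>\lambda$.

The $m_n$ gates contain $\lfloor m_n/k\rfloor$ disjoint groups of $k$ consecutive ones, and $\lfloor m_n/k\rfloor>m_{n+1}-m_n$. So for one group $J$, every other gate between its first and last members has strength at most $t_{n+1}$.

Let the *class* of $w$ be the set of all walks obtained by refilling the gates in $J$. By Lemma 3.2, its members are SAWs of range at most $CK$. In each of them, $J$ consists of exactly those gates, from its first member to its last, whose strength exceeds $t_n-\lambda$. A class is therefore determined by any one of its members, two gates of positive strength, and the number $n$. It follows that each walk lies in at most $CK^3$ classes, and that the weights of all classes sum to at most $CK^3\chi_{CK}$.

Now sample a walk from a given class with probability proportional to its weight. The $k$ fillings are independent. Each is chosen from a set of bounded size, with weights between $(z_c/2)^{\ell_0}$ and $1$. By the choice of $\ell_0$, their displacements $\xi_1,\dots,\xi_k$ take each value in $\{0,1\}^b$ with probability at least $c$.

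Let $u$ be a vertex not after the start of the first gate of $J$, and $v$ a vertex not before the end of the last. Then
$$\pi(u)^{-1}\pi(v)=a_0\xi_1a_1\cdots\xi_ka_k=\Big(\sum_{l=1}^kA_l\xi_l\Big)\,a_0a_1\cdots a_k, \tag{1}$$
where $A_l$ is conjugation by $a_0\cdots a_{l-1}$ and the sum is taken in $Y$. The elements $a_1,\dots,a_{k-1}$ are fixed by the class. As $u$ and $v$ vary, $(a_0,a_k)$ takes at most $CK^2$ values, which are also fixed by the class.

For (1) to lie in a given coset of $Z$, coordinates $2,\dots,b$ of the sum must take given values. We can sample each $\xi_l$ by first tossing a coin with a fixed positive success probability, and on success choosing $\xi_l$ uniformly in $\{0,1\}^b$. Except with probability $e^{-ck}$, there are at least $ck$ successes. Condition on the coins and on the remaining $\xi_l$, and reveal coordinates $b,b-1,\dots,2$ of the uniform ones in this order.

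The matrices $A_l$ are upper unitriangular. So each coordinate of the sum is a fresh binomial variable plus a quantity already revealed. The probability in question is therefore at most $Ck^{-(b-1)/2}$.

Walks as in the statement thus make up at most a proportion $C|\Delta|K^2k^{-(b-1)/2}$ of the class to which we assigned them. Summing over classes completes the proof. ∎

## 4 Switching

Let $\tau\in\phi(\Gamma)$ be a positive power of $e_{b+1}$, and let $|\tau|$ be its word length. Then $\tau$ commutes with $Y$, and $x\tau x^{-1}\tau^{-1}\in Y$ for every $x\in L$.

Let $w_1,w_2$ be SAWs starting in $Q$, and put
$$A=\pi(w_1),\qquad B=\pi(w_2),\qquad R=\rho_r(w_1)+\rho_r(w_2)+|\tau|+1 .$$
A symmetric set $U\subseteq Y$ containing the identity is *admissible* if it contains
$$xsx^{-1}\quad(s\in S\cap Y)\qquad\text{and}\qquad x\tau x^{-1}\tau^{-1}$$
whenever the image of $x$ in $L/N$ is a product of at most $R$ images of elements of $S$.

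The whole group $Y$ is admissible. So is the box
$$\{y\in Y:\|y\|_\infty\le CR^b\}. \tag{2}$$
Indeed, conjugation on $N_{b+1}$ factors through $L/N$, and a product of $R$ unitriangular matrices of size $b+1$ from a fixed finite set has entries $O(R^b)$.

Fix an admissible $U$ and an integer $T\ge1$. We call $g\in\phi(\Gamma)$ a *$T$-tight placement* if
$$2\le d(A,gB)\le|\tau|+1\qquad\text{and}\qquad d(A,ygB)\ge d(A,gB)\ \text{ for all }y\in U^T .$$

**Lemma 4.1.** *For every $x\in A$ there is a $T$-tight placement in $\langle\tau\rangle U^{T''}x$, where $T''\le CT\rho_b(w_1)\rho_b(w_2)$.*

*Proof.* Let
$$X=\{g:d(A,gB)\le1\}=A(S\cup\{1\})B^{-1}.$$
This set contains $x$, and it meets at most $C\rho_b(w_1)\rho_b(w_2)$ cosets of $Y$. Put $T'=1+(|\tau|+1)T$.

Starting from $g=x$, move repeatedly to an element of $X\cap\tau^hU^{T'}g$ with $h\ge1$, as long as there is one. No coset of $Y$ is visited twice. So after at most $C\rho_b(w_1)\rho_b(w_2)$ moves we reach $g_*\in X$ with
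$$\tau U^{T'}g_*\cap X=\emptyset. \tag{3}$$

Choose $x'\in g_*B$ with $d(A,x')\le1$, and let $g=x'\tau x'^{-1}g_*$. Then $g\in\tau Ug_*$. Since $gB$ contains $x'\tau$, we have $d(A,gB)\le|\tau|+1$.

Now replace $g$ by $yg$ with $y\in U^T$ whenever this decreases $d(A,gB)$. There are at most $|\tau|+1$ such steps, so the final $g$ lies in $\tau U^{T'}g_*$. By (3), it satisfies $d(A,gB)\ge2$, and so it is $T$-tight. ∎

**Construction 4.2.** Let $g$ be $T$-tight, and let $x_0,\dots,x_\ell$ be a geodesic from $A$ to $gB$. Lift it to adjacent cells $Q_0,\dots,Q_\ell$ such that $w_1$ visits $Q_0$. Translate $w_2$ by an element of $\phi^{-1}(g)$ so that the translate $\tilde w_2$ visits $Q_\ell$.

Choose an edge between each pair of consecutive cells, and join these edges by shortest paths inside the cells. In $Q_0$ and $Q_\ell$, use shortest paths to the vertex sets of $w_1$ and $\tilde w_2$. We obtain a SAW $\eta$ of bounded length from $w_1$ to $\tilde w_2$, which meets them only at its ends. We call $\eta$ the *connector*.

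The ends of $\eta$ cut each of $w_1$ and $\tilde w_2$ into two *arms*. Match the arms of $w_1$ with those of $\tilde w_2$ in either of the two possible ways. Each matched pair gives an *output*: follow the arm of $w_1$ to $\eta^-$, then $\eta$, then the arm of $\tilde w_2$ away from $\eta^+$. In both outputs we mark the part of $\eta$ in $Q_1$. This operation is a *switching* at $g$.

**Lemma 4.3.** *Switchings have the following properties.*

1. *Both outputs are SAWs, and the marked parts are gates of strength greater than $T$.*
2. *The total length of the outputs is at most $|w_1|+|w_2|+C$. For every $a$, each output has $\rho_a\le\rho_a(w_1)+\rho_a(w_2)+C$.*
3. *A given pair of marked outputs, each taken up to translation, arises from at most $C$ triples $(w_1,w_2,g)$.*
4. *For a given $a$, the matching can be chosen so that both outputs have $\rho_a\ge\frac12\min\{\rho_a(w_1),\rho_a(w_2)\}$.*

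*Proof.* The walks $w_1$ and $\tilde w_2$ have disjoint projections, so the outputs are self-avoiding. Consider the three sets
$$A,\qquad\{x_1\},\qquad\{x_2,\dots,x_\ell\}\cup gB .$$
Suppose that left multiplication by some $y\in U^T$ takes a point of one of them to a point of a later one. The metric is left-invariant, so following the geodesic gives $d(yA,gB)<\ell$. Since $U^T$ is symmetric, this contradicts tightness.

The generators of the norm of either output lie in $U$, by admissibility. Hence the gaps between the three sets exceed $T$. In particular, neither $x_0$ nor $x_2$ lies in $x_1Y$, for otherwise a gap would be at most $1$. So the marked part is a sojourn. Its length is less than $|Q|\le\ell_0$, which proves (1).

Statement (2) holds because $\eta$ has bounded length.

For (3), the action is free, so there is exactly one way to translate the second output so that the two marked gates start at the same vertex. There are then boundedly many possibilities for $\eta$, and for the orientations of the arms. These determine $w_1$ and $\tilde w_2$, and hence $g=\pi(w_1^-)^{-1}\pi(\tilde w_2^-)$.

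For (4), one arm of each walk carries at least half of its value of $\rho_a$. Put these two arms in different outputs. ∎

## 5 Walks with prescribed displacement

The goal of this section is the following estimate.

**Proposition 5.1.** *For every $p>0$ there is $r=r(p)$ with the following property. If $N$ has rank $r$, then for all $K\ge1$ and $g\in L$, the SAWs $w$ with*
$$K\le\rho(w)<2K\qquad\text{and}\qquad D(w)\in gZ$$
*have weight at most $CK^{-p}\chi_{CK}$. The constant does not depend on $g$.*

We first show that it suffices to find polynomially many tight placements.

**Lemma 5.2.** *Let $0<\alpha\le1$, $0<\theta\le\alpha/5$ and $p>0$. There is $b_0=b_0(\alpha,\theta,p)$ with the following property.*

*In the setting of Sections 3 and 4, let $b\ge b_0$ and $k=\lceil K^\theta\rceil$. Suppose that $\mathcal W_0,\mathcal W_1,\dots$ are sets of SAWs and $C_0,C_1,\dots$ are constants independent of $K$ such that:*

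- *(a) walks in $\mathcal W_n$ have range at most $C_nK$;*
- *(b) any two walks in $\mathcal W_n$ have at least $K^\alpha/C_n$ placements which are $k^3$-tight, and at each of them there is a switching with both outputs in $\mathcal W_{n+1}$.*

*Then for every $g\in L$, the walks in $\mathcal W_0$ with displacement in $gZ$ have weight at most $CK^{-p}\chi_{CK}$.*

*Proof.* Put
$$n_0=\lceil4p/\alpha\rceil,\qquad b_0=1+2^{n_0+1}(p+6)/\theta .$$
We use only $n_0$ rounds of switching, so constants may depend on $n\le n_0$. We may assume that $K$ is large. Call a gate *strong* if its strength exceeds $k^3$.

We define sets $\mathcal D_n$ of $2^n$-tuples of walks in $\mathcal W_n$. Let $\mathcal D_0$ be the set of walks in the conclusion. Given two tuples in $\mathcal D_n$, switch the $l$-th entry of the first with the $l$-th entry of the second, for every $l$, in all the ways provided by (b). This produces $m$-tuples, where $m=2^{n+1}$. Let $\mathcal D_{n+1}$ consist of those in which every walk has at most $K^{\alpha/4}$ strong gates, and let $\mathcal E_{n+1}$ consist of the others.

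Write $F_n$ and $E_n$ for the weights of $\mathcal D_n$ and $\mathcal E_n$. By Lemma 4.3, a tuple with one marked strong gate in each entry arises in boundedly many ways, and the weights before and after are comparable. Since no entry has more than $CK$ strong gates,
$$F_n^2\,K^{\alpha m/2}\le C\big(K^{\alpha m/4}F_{n+1}+K^mE_{n+1}\big). \tag{4}$$

We now bound $E_{n+1}$. A tuple in $\mathcal E_{n+1}$ was obtained from $m$ walks of $\mathcal D_0$, which we call its ancestors. The two walks in a switching never have a common ancestor. By induction, it follows that:

- each entry of the tuple is made of at most one piece of each ancestor, together with boundedly many edges from connectors;
- each ancestor is the concatenation of its pieces.

Here a piece is a sub-walk, possibly translated and reversed.

Some entry $w$ has more than $K^{\alpha/4}$ strong gates. Since $\theta\le\alpha/5$, one of its pieces contains at least $k$ of them. The ancestor of this piece has displacement in $gZ$, and its other pieces lie in distinct other entries. The displacement of a sub-walk of any one entry takes at most $CK^2$ values. As $Z$ is central, the displacement of our piece therefore lies in $\Delta Z$, where $\Delta$ depends only on $g$ and the other $m-1$ entries, and $|\Delta|\le CK^{2m}$.

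Fix the other entries and apply Proposition 3.3 to $w$. This gives
$$E_{n+1}\le CK^{2m+5-\theta(b-1)/2}\,\chi_{CK}^{\,m}.$$
Since $2\le m\le2^{n_0}$, the choice of $b_0$ yields $E_{n+1}^{1/m}\le CK^{-p-1}\chi_{CK}$.

Put $f_n=F_n^{1/2^n}$. Taking $m$-th roots in (4), we obtain
$$f_n\le CK^{-\alpha/4}f_{n+1}+CK^{-p}\chi_{CK}.$$
By (a), $f_{n_0}\le\chi_{CK}$. Iterating the last inequality gives $f_0\le CK^{-p}\chi_{CK}$. ∎

*Proof of Proposition 5.1.* We choose integers $i<j<r$ and exponents $\alpha_i,\alpha_j,\alpha_r$, in this order:
$$
\begin{aligned}
\alpha_i&=\tfrac14, & i-1&\ge b_0(\alpha_i,\alpha_i/5,p),\\
\alpha_j&=\tfrac1{100i}, & j-1&\ge\max\{b_0(\alpha_j,\alpha_j/5,p),\ b_0(\tfrac12,\alpha_j,p)\},\\
\alpha_r&=\alpha_j/j, & r-1&\ge b_0(\alpha_r,\alpha_r/5,p).
\end{aligned}
$$
These choices depend only on $p$.

We divide the walks in the statement into the following cases. In each case we first apply Lemma 2.2 with the relevant $Y$. By Remark 2.3, this only affects constants, and replaces $gZ$ by boundedly many cosets.

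*Case 1: $\rho_a(w)\ge K^{\alpha_a}$ for some $a\in\{i,j,r\}$.* For each such $a$, take $b=a-1$ and $U=Y$. Let $\mathcal W_n$ consist of the SAWs with
$$\rho\le C_nK,\qquad\rho_a\ge K^{\alpha_a}/C_n .$$
Since $\langle\tau\rangle Y\subseteq N_a$, Lemma 4.1 gives a $k^3$-tight placement in every coset of $N_a$ met by $\pi(w_1)$. By parts (2) and (4) of Lemma 4.3, the outputs can be kept in $\mathcal W_{n+1}$, if the $C_n$ increase fast enough. So Lemma 5.2 applies with $\alpha=\alpha_a$ and $\theta=\alpha_a/5$.

*Case 2: $\rho_a(w)<K^{\alpha_a}$ for all $a\in\{i,j,r\}$.* Take $b=j$ and $\theta=\alpha_j$. Let $\mathcal W_n$ consist of the SAWs with
$$K/C_n\le\rho\le C_nK,\qquad\rho_a\le C_nK^{\alpha_a}\quad(a=i,j,r).$$
For two such walks, let $U$ be the box (2). Its radius is at most $CK^{j\alpha_r}=CK^{\alpha_j}$. With $T=k^3$, the number $T''$ in Lemma 4.1 is at most $CK^{3\alpha_j+2\alpha_j}$. So $U^{T''}$ is contained in a box of radius $CK^{6\alpha_j}$.

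Lemma 4.1 assigns a tight placement to every $x\in\pi(w_1)$. If this placement is $g'$, then $x\in\langle\tau\rangle U^{T''}g'$. The first $i$ coordinates of $\tau$ vanish, so this set meets each coset of $N_i$ in at most $CK^{6i\alpha_j}$ points. Each placement is therefore assigned to at most
$$C\rho_i(w_1)K^{6i\alpha_j}\le CK^{1/4+6/100}\le CK^{1/2}$$
points. Hence there are at least $cK^{1/2}$ tight placements.

By parts (2) and (4) of Lemma 4.3, the latter with $a=0$, the outputs can again be kept in $\mathcal W_{n+1}$. So Lemma 5.2 applies with $\alpha=1/2$. ∎

## 6 Walks of bounded range

From now on we work with the original group $\Gamma$. If $\phi$ has finite kernel, there are only finitely many SAWs of range at most $K$. In general we need the following variant of the argument of Hammersley and Welsh [11].

**Lemma 6.1.** *For every $K$ we have $\chi_K(z_c)<\infty$.*

*Proof.* Let $h\colon L\to\mathbb Z$ be a non-zero homomorphism, and call $h(\pi(v))$ the *level* of $v$. Choose an edge from $q^+\in Q$ to $\gamma_0q^-$, with $q^-\in Q$, along which the level increases. Write $d_Q$ for the distance inside $Q$. For $v=\gamma q$ with $q\in Q$, put
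$$h^\pm(v)=|Q|\,h(\pi(v))\mp d_Q(q,q^\pm).$$
A *top* of a walk is a vertex of it maximising $h^+$, and a *bottom* is one minimising $h^-$. Tops lie on its highest level and bottoms on its lowest. The *width* of the walk is $\max h^+-\min h^-$. A *bridge* is a SAW which starts at a bottom and ends at a top in a different cell.

Prolong a bridge by a shortest path inside the cell from its end to the copy of $q^+$. Do the same from its start to the copy of $q^-$. These paths avoid the bridge by extremality, and they avoid each other because they lie in different cells.

Prolonged bridges can be joined by copies of the chosen edge. The result is a SAW, since the bridges occupy disjoint intervals of levels. If all $n$ bridges have the same level difference $t$, they can be recovered from it in at most $C^n$ ways. So the weight $B_t(z)$ of such bridges satisfies $(cB_t(z))^n\le\chi(z)<\infty$ for every $n$. Hence $B_t(z)\le1/c$ for all $z<z_c$, and therefore also at $z_c$.

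Let $W_m$ be the weight at $z_c$ of the SAWs of width at most $m$. It vanishes for $m<-2|Q|$. Given a SAW of width $m$, let $u$ be its first bottom. Let $v$ be the last top which comes after $u$ and lies outside the cell of $u$; if there is none, let $v=u$.

The part before $u$ contains no bottom. The part from $u$ to $v$ is a bridge or is trivial. All tops after $v$ lie in the cell of $u$, so there are at most $|Q|$ of them. After deleting boundedly many vertices and edges, we are left with at most one bridge, and at most $|Q|+2$ walks of width less than $m$. By induction, every $W_m$ is finite.

Walks of range at most $K$ have width at most $CK$, so the lemma follows. ∎

## 7 Proof of main results

Assume that $N$ has rank $r(p)$, for some $p\ge3$. Define
$$M(z)=\sup_{K\ge1}\frac{\chi_K(z)}K,\qquad P(z)=\sum_{w:\ D(w)\in Z}\rho(w)\,z^{|w|},$$
where the sum is over SAWs. Both are finite for $z<z_c$.

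**Proposition 7.1.** *The functions $M$ and $P$ are bounded on $[z_c/2,z_c)$. On this interval we also have*
$$\chi(z)^2\le C\,\frac{d}{dz}\big(z\chi(z)\big). \tag{5}$$

*Proof.* Apply Section 4 with $b=0$, $\tau=e_1$, $U=\{1\}$ and $T=1$. Lemma 4.1, with $x$ the identity, gives every pair of SAWs a tight placement $g\in Z$. Switch at $g$, matching the two initial arms with each other.

The first output then runs from $w_1^-$ to $\tilde w_2^-$, so its displacement is $g\in Z$. In each output, the number of possible marks is at most the range. Using Lemma 4.3 for inputs of range at most $K$, we get
$$\chi_K^2\le C\,P\cdot K\chi_{CK}\le C\,P\,MK^2 .$$
Dividing by $K^2$ and taking the supremum over $K$ gives
$$M\le CP. \tag{6}$$

On the other hand, let $K_0$ be a power of $2$. Splitting the range dyadically and applying Proposition 5.1, we find
$$P\le K_0\chi_{K_0}+\sum_{K=2^l\ge K_0}2K\cdot CK^{-3}\cdot MK\le K_0\chi_{K_0}(z_c)+\frac{CM}{K_0}. \tag{7}$$
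The constants in (6) and (7) do not depend on $K_0$. Choose $K_0$ so large that together they give $M\le CK_0\chi_{K_0}(z_c)+M/2$. By Lemma 6.1, $M$ is bounded, and then $P$ is bounded by (7).

Finally, apply the same switching to all pairs of SAWs, and bound the number of marks in the second output by its number of vertices. This gives
$$\chi^2\le CP\sum_w(|w|+1)z^{|w|},$$
which is (5). ∎

By monotone convergence and Proposition 5.1, we have the following estimates at $z=z_c$, for all $K\ge1$ and $g\in L$:
$$\chi_K(z_c)\le CK,\qquad f_K(g):=\sum_{\substack{K\le\rho(w)<2K\\ D(w)=g}}z_c^{|w|}\le CK^{1-p}. \tag{8}$$

*Proof of Theorem 1.1.* Take $p=3$ and $H_0=r(3)^2$. By translation we may assume that $o\in Q$.

By (8), $\|f_K\|_2^2\le\|f_K\|_\infty\|f_K\|_1\le C/K$. Grouping the vertices according to their projection, we obtain
$$\sum_v\mathcal G(o,v)^2\le\Big\|\sum_{K=2^l}f_K\Big\|_2^2\le\Big(\sum_{K=2^l}CK^{-1/2}\Big)^2<\infty .$$
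This is the bubble condition.

Let $a_n$ be $\mu^{-n}$ times the number of SAWs of length $n$ starting in $Q$. Then $a_{m+n}\le a_ma_n$ and $a_n^{1/n}\to1$, so $a_n\ge1$.

By (5), the derivative of $1/(z\chi(z))$ is at most $-c$. Integrating up to $z_c$ gives $\chi(z)\le C/(z_c-z)$. Taking $z=z_c(1-\frac1{2n})$, we find that $\sum_{m\le n}a_m\le Cn$. Following [13], we average the inequality
$$\sqrt{a_n}\le\sqrt{a_ma_{n-m}}\le\tfrac12(a_m+a_{n-m})$$
over $0\le m\le n$. This yields $a_n\le C$, and hence the upper bound on $c_n$.

For the lower bound, let $g_m$ be the weight at $z_c$ of the SAWs of length $m$ with both ends in $Q$. The bubble condition holds at every vertex, so $\sum_mg_m<\infty$.

Split a SAW of length $n'$ starting in $Q$ at its last visit to $Q$. Its second part, preceded by a path from $o$ inside $Q$, is a SAW from $o$. Therefore
$$1\le a_{n'}\le C\sum_{m\le n'}g_m\sum_{l=0}^{|Q|}c_{n'-m+l}\,\mu^{-(n'-m+l)}.$$
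By the upper bound, there is $m_0$ such that the terms with $m>m_0$ contribute at most $1/2$. Take $n'=n+m_0$. Then $c_{n''}\ge c\mu^{n''}$ for some $n''$ between $n$ and $n+m_0+|Q|$. The degrees are bounded, so $c_{n''}\le Cc_n$, and the lower bound follows. ∎

*Proof of Theorem 1.2.* We may assume that $p\ge1$. Take $H(p)=r(p+2)^2$, so that the proof of Theorem 1.1 applies, and (8) holds with $p+2$ in place of $p$. All weights below are taken at $z_c$.

By (8), the SAWs from $o$ to $v$ of range at least $K$ have weight at most $CK^{-p-1}$.

The SAWs of range at most $K$ have total weight at most $CK$. Hence there is $1\le m\le C'K$ such that those of length $m$ have weight at most $1/2$. Cut a walk of length $n$ into pieces of length $m$ and a remainder. Since $a_l\le C$ for all $l$, the SAWs of length $n$ and range at most $K$ have weight at most $C2^{-n/(C'K)}$.

Choose $K=n^{p/(p+1)}$. The SAWs of length $n$ from $o$ to $v$ then have weight at most $Cn^{-p}$. Dividing by $c_n\mu^{-n}\ge C_1$ completes the proof. ∎
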